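\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsfonts,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\DeclareMathOperator{\UT}{UT}
\DeclareMathOperator{\Hom}{Hom}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}

\begin{document}

\title{Finitely presented solvable groups and profinite completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely presented residually finite solvable group $G$ with infinitely many pairwise non-isomorphic finitely presented subgroups $P$ such that $P\hookrightarrow G$ induces an isomorphism $\widehat{P}\cong\widehat{G}$.
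Hence Grothendieck's problem on profinite completions has a negative answer for finitely presented solvable groups.
The group $G$ has Fitting length three, which is the least possible.
We also show that $G$ has an infinite chief factor and continuum many conjugacy classes of maximal subgroups of infinite index.
\end{abstract}

\maketitle

\noindent \textbf{AMS Classification numbers (2020)} Primary: 20E18, 20F16; Secondary: 20E26, 20E28, 20F05

\section{Introduction}\label{sec:intro}

An inclusion $P<G$ of finitely generated residually finite groups is a \emph{Grothendieck pair} if the induced map of profinite completions $\widehat{P}\to\widehat{G}$ is an isomorphism. The pair is \emph{trivial} if $P=G$.
In 1970, Grothendieck asked whether every such pair of finitely presented groups is trivial \cite{Gro}.

Platonov and Tavgen' found nontrivial pairs of finitely generated groups inside a direct product of two free groups \cite{PT86}. Further finitely generated examples appear in \cite{BL}, \cite{Pyb} and \cite{KS}.
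The problem as Grothendieck posed it was solved by Bridson and Grunewald \cite{BG}, and Bridson later found a finitely presented group containing infinitely many non-isomorphic finitely presented subgroups with this property \cite{Bri}.
These finitely presented examples come from the Rips construction and a quotient without finite images. They contain non-abelian free subgroups, and the method is unavailable for solvable groups, since a nontrivial finitely generated solvable group always has a nontrivial finite image.

For solvable groups there are results in both directions.
By theorems of Hall \cite{Hall} and Roseblade \cite{Ros}, a finitely generated nilpotent-by-polycyclic group has no proper profinitely dense subgroup, so it contains no nontrivial Grothendieck pair.
This applies to finitely generated metabelian groups, even though infinitely many finitely presented metabelian groups can share a profinite completion \cite{Pic}.
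On the other hand, Tavgen' constructed a nontrivial Grothendieck pair of finitely generated solvable groups (\cite{Tav}, see also \cite{PT90}).
Finite presentability is a severe restriction on a solvable group \cite{BS}, and to our knowledge the following case of Grothendieck's problem has remained open.

\begin{ques}\label{ques:main}
Is every Grothendieck pair of finitely presented solvable groups trivial?
\end{ques}

We show that the answer is no.

\begin{thm}[Theorem \ref{thm:main1}]\label{thm:intro1}
There exist a residually finite solvable group $G$ and subgroups $G=P_0>P_1>P_2>\cdots$ such that:
\begin{enumerate}[label=(\arabic*)]
\item every $P_j$ is finitely presented, and $P_{j+1}$ has infinite index in $P_j$;
\item every inclusion $P_j\hookrightarrow G$ induces an isomorphism $\widehat{P_j}\cong\widehat{G}$;
\item the groups $P_j$ are pairwise non-isomorphic;
\item $G$ is abelian-by-nilpotent-by-abelian.
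\end{enumerate}
\end{thm}

By Hall's theorem, $G$ cannot be nilpotent-by-nilpotent, so the Fitting length in (4) is optimal.
We know of no earlier nontrivial Grothendieck pair of finitely presented amenable groups.

Hall also constructed a finitely generated solvable group with an infinite chief factor and a maximal subgroup of infinite index \cite{Hall}. Cornulier found one with uncountably many maximal subgroups (see \cite{ACR}).
Our second theorem shows that all of this can happen in a finitely presented residually finite group.

\begin{thm}[Theorem \ref{thm:main2}]\label{thm:intro2}
There exists a finitely presented residually finite solvable group with:
\begin{enumerate}[label=(\arabic*)]
\item an infinite chief factor;
\item $2^{\aleph_0}$ conjugacy classes of maximal subgroups of infinite index.
\end{enumerate}
\end{thm}

As in \cite{PT86} and \cite{BG}, the subgroups are fiber products over quotients that are not residually finite.
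Ours are obtained by gluing two dynamical systems.
A group $H$ of triangular matrices acts on a Cantor set $X$, with closed invariant subsets $X_1$ and $X_2$.
Points with finite orbit are dense in each $X_i$, but $Y=X_1\cap X_2$ is nonempty and contains no such point.
Finite quotients of a module of locally constant functions only see finite orbits. They therefore cannot distinguish
\[
\{(\phi_1,\phi_2):\phi_1=\phi_2\text{ on }Y\}\quad\text{from}\quad C(X_1)\oplus C(X_2).
\]
The absence of finite orbits in $Y$ is a version of the mechanism behind Abels' finitely presented solvable group that is not residually finite \cite{Abe}.

The main difficulty is to make these modules part of finitely presented solvable groups.
For this we let cube roots of unity, with \emph{quadratic} polynomials on $X$ as exponents, act by multiplication.
Quadratic terms make the required relations additive in each variable (Lemma~\ref{lem:key}).
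They can then be propagated from finitely many instances by the method of Baumslag \cite{Bau} and Bieri--Strebel \cite{BS}.

Section~\ref{sec:prelim} collects what we need about profinite completions and tame modules.
Section~\ref{sec:main1} contains the construction and the proof of Theorem~\ref{thm:intro1}, and Section~\ref{sec:main2} deduces Theorem~\ref{thm:intro2}.

\section{Preliminaries}\label{sec:prelim}

We write ${}^ab=aba^{-1}$ and $[a,b]=aba^{-1}b^{-1}$.

\subsection{Profinite completion and fiber product}

The profinite completion $\widehat{G}$ is the inverse limit of the finite quotients of $G$. We use the following standard criterion.

\begin{fact}\label{fact:criterion}
Let $P<G$. If $P$ maps onto every finite quotient of $G$, and every homomorphism from $P$ to a finite group extends to $G$, then $\widehat{P}\to\widehat{G}$ is an isomorphism.
\end{fact}

The \emph{fiber product} of two epimorphisms $f_i:A_i\to Q$ is the group of all $(a_1,a_2)\in A_1\times A_2$ with $f_1(a_1)=f_2(a_2)$.

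For a profinite space $X$ and an abelian group $D$, let $C(X,D)$ denote the group of locally constant maps $X\to D$.
Every locally constant map on a closed subset extends to $X$.
If $D$ is a finite field, each ideal of $C(X,D)$ consists of all functions vanishing on some closed subset, and the ideal has finite index exactly when that subset is finite.

\subsection{Tame modules}\label{subsec:tame}

In this subsection, $k$ is a finite prime field and $T$ is a finitely generated free abelian group. Tensor products are over $k$ and carry the diagonal action.
The ideas are those of Bieri and Strebel \cite{BS}. We include proofs of the two forms in which we use them.

\begin{defn}
A homomorphism $\chi:T\to\RR$ is \emph{regular} for a $kT$-module $A$ if some $\lambda\in kT$ supported in $\{g:\chi(g)>0\}$ acts on $A$ as the identity.
Two finitely generated $kT$-modules $A,B$ are \emph{linked} if, for every $\chi\neq0$, either $\chi$ is regular for $A$ or $-\chi$ is regular for $B$.
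\end{defn}

A module linked with itself is tame in the sense of \cite{BS}, so the main theorem of that paper gives the following.

\begin{thm}[Bieri--Strebel \cite{BS}]\label{thm:BS}
If $A$ is linked with itself, then $A\rtimes T$ is finitely presented.
\end{thm}

Let $\mathcal{A}\subset A$ and $\mathcal{B}\subset B$.
Call a relation $\sim$ between $\mathcal{A}$ and $\mathcal{B}$ \emph{closed} if $a\sim b$ holds whenever $b$ lies in the span of $\{b':a\sim b'\}$, and whenever $a$ lies in the span of $\{a':a'\sim b\}$.

\begin{lem}\label{lem:propagate}
Let $A,B$ be linked, and let $\mathcal{A},\mathcal{B}$ be the unions of the $T$-orbits of finite generating sets of $A,B$.
There is a finite set $\Phi\subset\mathcal{A}\times\mathcal{B}$ such that every closed $T$-invariant relation containing $\Phi$ is all of $\mathcal{A}\times\mathcal{B}$.

In particular, a $T$-invariant relation between $A$ and $B$ that contains $\Phi$ and is preserved by addition in each variable is all of $A\times B$.
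\end{lem}
\begin{proof}
View $T$ as the integer lattice in a Euclidean space.
By compactness of the sphere, there are constants $\delta,C>0$ with the following property. For each unit vector $\xi$, there is $\lambda\in kT$, supported in the ball of radius $C$, such that either
\begin{enumerate}[label=(\roman*)]
\item $\lambda$ acts as the identity on $A$, and $\langle\xi,h\rangle\geq\delta$ on its support; or
\item $\lambda$ acts as the identity on $B$, and $\langle\xi,h\rangle\leq-\delta$ on its support.
\end{enumerate}
Let $\Phi$ consist of the pairs $(a,gb)$, where $a,b$ are among the given generators and $|g|\leq C^2/\delta$.
We prove $a\sim gb$ for all $g$ by induction on $|g|^2$.
Suppose $|g|>C^2/\delta$, and take $\xi=g/|g|$.
In case (i), each $h$ in the support of $\lambda$ satisfies
\[
|g-h|^2\leq|g|^2-2\delta|g|+C^2<|g|^2 .
\]
So $ha\sim gb$ by induction and invariance. Since $a=\lambda a$, closedness gives $a\sim gb$. Case (ii) is symmetric.
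The last assertion follows because $\mathcal{A}$ and $\mathcal{B}$ span $A$ and $B$.
\end{proof}

Our linked modules come from rings of rational functions.

\begin{defn}
A \emph{basic module} is the ring $L$ of elements of $k(t)$ with no poles outside a finite set $S$ of places, with $T$ acting by multiplication through a homomorphism $\omega:T\to L^\times$.
We allow $S=\emptyset$, in which case $L=k$.
A family of basic modules $(L_\nu,S_\nu,\omega_\nu)$, $1\leq\nu\leq n$, is \emph{tame} if, for every choice of one place $v_\nu$ from each nonempty $S_\nu$, there is $g\in T$ with all $v_\nu(\omega_\nu(g))>0$.
Such a $g$ is called \emph{positive} for the choice.
\end{defn}

\begin{lem}\label{lem:tame}
If $L_1,\dots,L_n$ is a tame family, then $A=L_1\otimes\cdots\otimes L_l$ and $B=L_{l+1}\otimes\cdots\otimes L_n$ are finitely generated and linked.
\end{lem}
\begin{proof}
The ring $A$ is a finitely generated subalgebra of $k(t_1,\dots,t_l)$, and $g\in T$ acts as multiplication by $\omega(g)=\prod_{\nu\leq l}\omega_\nu(g)(t_\nu)$.
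Let $w$ be a Krull valuation of this field.
Its restriction to $k(t_\nu)$ is either nonnegative on $L_\nu$, and then zero on $\omega_\nu(T)$, or equivalent to a place $v_\nu\in S_\nu$.
In the first case, pick $v_\nu\in S_\nu$ arbitrarily if $S_\nu\neq\emptyset$.
If $g$ is positive for this choice, then $w(\omega(g))\geq0$, and the inequality is strict unless $w\geq0$ on $A$.

It follows that every valuation that is nonnegative on the group $\omega(T)$ is nonnegative on $A$. So $A$ is integral over the image of $kT$, and hence is a finitely generated module. The same holds for $B$.

Suppose that $\chi$ is not regular for $A$.
Then the span of $\{\omega(g):\chi(g)>0\}$ is a proper ideal in the span of $\{\omega(g):\chi(g)\geq0\}$.
By Chevalley's extension theorem, some valuation $w$ is positive on this ideal.
Consider the places chosen above for $w$. Every positive $g$ has $w(\omega(g^{-1}))\leq0$, and therefore $\chi(g)\geq0$.

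If in addition $-\chi$ is not regular for $B$, we obtain a choice of places for the whole family such that $\chi$ vanishes on all positive elements.
Let $g_0$ be positive. For any $g\in T$, the element $g_0^{\,j}g$ is positive for large $j$, so $\chi(g)=0$. Thus $\chi=0$.
\end{proof}

\section{Solvable groups and Grothendieck pairs}\label{sec:main1}

The aim of this section is the following theorem.

\begin{thm}\label{thm:main1}
There exist a residually finite solvable group $G$ and subgroups $G=P_0>P_1>P_2>\cdots$ such that:
\begin{enumerate}[label=(\arabic*)]
\item every $P_j$ is finitely presented, and $P_{j+1}$ has infinite index in $P_j$;
\item every inclusion $P_j\hookrightarrow G$ induces an isomorphism $\widehat{P_j}\cong\widehat{G}$;
\item the groups $P_j$ are pairwise non-isomorphic;
\item $G$ is abelian-by-nilpotent-by-abelian.
\end{enumerate}
\end{thm}

\subsection{The construction of groups with isomorphic profinite completions}\label{subsec:construction}

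Let $k=\FF_3$, and consider the irreducible polynomials
\[
p_1=1+t,\qquad p_2=1-t,\qquad p_3=1+t^2,\qquad p_4=1+t-t^2 .
\]
Put
\[
R_0=k[t,(p_1p_2p_3p_4)^{-1}],\qquad R=R_0[t^{-1}],\qquad T_0=\langle p_1,p_2,p_3,p_4\rangle,\qquad T_1=\langle t\rangle\times T_0 .
\]
Every element of $T_0$ takes the value $1$ at $t=0$.
Let $T=T_0\times T_1^5$, viewed as a group of diagonal matrices $(\tau_1,\dots,\tau_6)$, and let
\[
H=\UT(6,R)\rtimes T .
\]
The essential point is that $\tau_1$ lies in $T_0$, so it cannot involve $t$.
For $i<j$, we denote the elementary matrices by $E_{ij}(r)$ and the subgroup they form by $E_{ij}$.

Define a $kH$-module
\[
U=ke_*\oplus R_0e_0\oplus Re_1\oplus\cdots\oplus Re_6 ,
\]
with summands $U_*,U_0,U_1,\dots,U_6$.
The group $H$ fixes $e_*$, multiplies $U_0$ by the diagonal entry $\tau_1$, and acts on $R^6=U_1\oplus\cdots\oplus U_6$ by matrices.
Let
\[
X=\{x\in\Hom_k(U,k):x(e_*)=1\},
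\]
with the topology of pointwise convergence and the dual action of $H$.
We regard $u\in U$ as the function $x\mapsto x(u)$ on $X$, so that $e_*$ is the constant $1$.
Let $V$ be the span of all products $uu'$ with $u,u'\in U$. It contains $U$.
A polynomial of degree at most two over $\FF_3$ is determined by its values, so $V$ is the symmetric square of $U$.

Finally, let
\[
\OO=\FF_7[s,s^{-1},(1+s)^{-1}],\qquad \Delta=\langle s,1+s\rangle\cong\ZZ^2,\qquad \Gamma=(V\rtimes H)\times\Delta ,
\]
and let $\zeta=2\in\FF_7$, a primitive cube root of unity.
Let $Z\subset X$ be closed and $H$-invariant, and let $D$ be an $\OO$-module. Then $\Gamma$ acts on $C(Z,D)$ by
\[
(q\phi)(x)=\zeta^{q(x)}\phi(x),\qquad (h\phi)(x)=\phi(h^{-1}x),\qquad (\delta\phi)(x)=\delta\,\phi(x)
\]
for $q\in V$, $h\in H$ and $\delta\in\Delta$.
The characters $\zeta^u$ with $u\in U$ span $C(X,\FF_7)$, and $\Delta$ spans $\OO$.
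Hence \emph{every $\Gamma$-submodule of a direct sum of such modules is closed under multiplication by $C(X,\OO)$.} We use this repeatedly.

Define two $H$-equivariant maps $\alpha,\beta:U_0\to U$ by
\[
\alpha(re_0)=re_0-r(0)e_*,\qquad \beta(re_0)=re_0-re_1 .
\]
Let $X_1$ and $X_2$ be the common zero sets in $X$ of $\alpha(U_0)$ and $\beta(U_0)$, respectively, and put $Y=X_1\cap X_2$.
Restriction to $R^6$ identifies each $X_i$ equivariantly with $\Hom_k(R^6,k)$. It identifies $Y$ with the set of functionals satisfying
\begin{equation}\label{eq:Y}
x(re_1)=r(0)\qquad\text{for all }r\in R_0 .
\end{equation}
In particular, $Y$ is infinite.

\begin{lem}\label{lem:orbits}
Points with finite $H$-orbit are dense in each of $X$, $X_1$ and $X_2$. There is no such point in $Y$.
\end{lem}
\begin{proof}
For a nonzero ideal $\mathfrak{a}$ of $R$, the submodule $(\mathfrak{a}\cap R_0)e_0\oplus\bigoplus_{i=1}^6\mathfrak{a}e_i$ has finite index in $U$, so functionals vanishing on it have finite orbit.
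Any given finite subspace of $U$ meets this submodule trivially for a suitable $\mathfrak{a}$.
This proves density in $X$. The same argument with $R^6$ proves density in $X_1$ and $X_2$.

Suppose that $x\in Y$ has finite orbit.
Then $x$ is fixed by $E_{12}(a)$ for some $a\neq0$. Evaluating on $Re_2$ shows that $x$ vanishes on $aRe_1$.
Write $a=t^na_0$ with $n\in\ZZ$, $a_0\in R_0$ and $a_0(0)\neq0$.
Since $t$ is a unit of $R$, we get $x(a_0e_1)=0$, contradicting \eqref{eq:Y}.
\end{proof}

For $m\geq0$, define
\[
M_m=\{(\phi_1,\phi_2)\in C(X_1,\OO)\oplus C(X_2,\OO):\ \phi_1\equiv\phi_2 \bmod (s-1)^m\text{ on }Y\},\qquad G_m=M_m\rtimes\Gamma .
\]
Equivalently, $G_m$ is the fiber product of the two restriction maps
\[
C(X_i,\OO)\rtimes\Gamma\longrightarrow C\bigl(Y,\OO/(s-1)^m\bigr)\rtimes\Gamma\qquad(i=1,2).
\]
We have $M_m/M_{m+1}\cong C(Y,\FF_7)$, so $G_{m+1}$ has infinite index in $G_m$.
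The normal subgroup $V\rtimes\UT(6,R)$ of $\Gamma$ is a nilpotent $3$-group, since $\UT(6,R)$ acts unipotently on $V$. The quotient $T\times\Delta$ is free abelian of finite rank.
Hence each $G_m$ is abelian-by-nilpotent-by-abelian.

\begin{prop}\label{prop:profinite}
For every $m$, the inclusion $G_m\hookrightarrow G_0$ induces an isomorphism $\widehat{G_m}\cong\widehat{G_0}$.
\end{prop}
\begin{proof}
Let $\Omega\subset X$ be a finite $H$-invariant set, and let $I_\Omega\subset C(X,\FF_7)$ be the ideal of functions vanishing on it. Put
\[
M_\Omega=C(\Omega\cap X_1,\OO)\oplus C(\Omega\cap X_2,\OO).
\]
By Lemma~\ref{lem:orbits}, $\Omega$ is disjoint from $Y$. So the restriction map $M_m\to M_\Omega$ is surjective for every $m$.
Its kernel is $I_\Omega M_m$. Indeed, an element of the kernel has compact support disjoint from $\Omega$, and some function in $I_\Omega$ equals $1$ on that support.

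Consider a homomorphism from $G_m$ to a finite group, and let $M'$ be the intersection of its kernel with $M_m$.
Then $M_m/M'$ is a finite $C(X,\FF_7)$-module. Its annihilator is an $H$-invariant ideal of finite index, so it equals some $I_\Omega$.
Therefore the homomorphism factors through $M_\Omega\rtimes\Gamma$.

The map $G_m\to M_\Omega\rtimes\Gamma$ is the restriction of $G_0\to M_\Omega\rtimes\Gamma$, so our homomorphism extends to $G_0$.
Applying the same argument to $G_0$ shows that $G_m$ maps onto every finite quotient of $G_0$. Now use Fact~\ref{fact:criterion}.
\end{proof}

\subsection{Being residually finite and non-isomorphic}

\begin{prop}\label{prop:rf}
The group $G_0$ is residually finite.
\end{prop}
\begin{proof}
The modules $C(\Omega,\OO/\mathfrak{b})$ are finite when $\Omega$ is a finite orbit and $\mathfrak{b}$ is a nonzero ideal of $\OO$.
By Lemma~\ref{lem:orbits}, the restriction maps to these modules separate the elements of $C(Z,\OO)$, for each $Z\in\{X,X_1,X_2\}$.
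Taking $Z=X_1,X_2$ shows that every nontrivial element of $M_0$ survives in a finite quotient of $G_0$.
Since $\Gamma$ acts faithfully on $C(X,\OO)$, taking $Z=X$ shows that $\Gamma=G_0/M_0$ is residually finite.
\end{proof}

\begin{prop}\label{prop:noniso}
Each isomorphism class contains only finitely many of the groups $G_m$.
\end{prop}
\begin{proof}
The group $\Gamma$ has no element of order $7$. So $M_m=\{g\in G_m:g^7=1\}$, and its $\Gamma$-submodules are the normal subgroups of $G_m$ that it contains.
Call a nonzero submodule \emph{uniform} if any two of its nonzero submodules intersect nontrivially.
Let $M^{(i)}=M_m\cap C(X_i,\OO)$ for $i=1,2$.

We first show that $M^{(i)}$ is uniform.
Every nonzero element of $R^6$ has infinite $T$-orbit. Comparing Fourier coefficients shows that $T$ acts ergodically on $X_i\cong\Hom_k(R^6,k)$ with Haar measure.
Hence any two nonempty invariant open subsets of $X_i$ meet.
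Given two nonzero submodules of $M^{(i)}$, we can therefore find elements of both that are nonzero at a common point.
So the submodules contain $a\phi$ and $a'\phi$, where $a,a'\in\OO$ are nonzero and $\phi$ is the indicator function of a nonempty clopen set. Both then contain $aa'\phi\neq0$.

Conversely, $X_i\setminus Y$ is dense in $X_i$ by Lemma~\ref{lem:orbits}.
Multiplying by an indicator function shows that a submodule with nonzero projection to $C(X_i,\OO)$ meets $M^{(i)}$ nontrivially.
So every uniform submodule lies in $M^{(1)}$ or in $M^{(2)}$.

Thus $M^{(1)}\oplus M^{(2)}$ is the sum of all uniform submodules. The group of automorphisms that $G_m$ induces on
\[
M_m/(M^{(1)}\oplus M^{(2)})\cong C\bigl(Y,\OO/(s-1)^m\bigr)
\]
therefore depends only on the isomorphism class of $G_m$.
This group is an extension of a $3$-group by a finitely generated abelian group, so its elements of $7$-power order have bounded order.
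For $m\geq1$, the order of $s$ in it is the least power of $7$ that is at least $m$. This tends to infinity with $m$.
\end{proof}

\subsection{A finite presentation of the acting group}\label{subsec:acting}

The next goal is to show that $\Gamma$ is finitely presented. Let
\[
I=\{*,0,2,3,4,5,6\}.
\]
The modules $U_a$ with $a\in I$, and the groups $E_{ij}$, are basic $kT$-modules.
The set of places is $\emptyset$ for $U_*$, it is $S_0=\{p_1,p_2,p_3,p_4,\infty\}$ for $U_0$, and it is $S_0\cup\{t\}$ for the others.
The group $T$ acts on $U_0$ through $\tau_1$, on $U_i$ through $\tau_i$, and on $E_{ij}$ through $\tau_i\tau_j^{-1}$.

The index $1$ is omitted from $I$ because $U_1$ is not finitely generated over $T$.
As in Abels' group, the elements of $U_1$ will be recovered as commutators.

\begin{lem}\label{lem:families}
The following families are tame, where $a,b,c,d\in I$ and repetitions are allowed:
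\begin{enumerate}[label=(\alph*)]
\item $U_a,U_b,U_c,U_d$;
\item $E_{ij},E_{i'j'}$;
\item $E_{ij},U_a,U_b$, provided $i\geq2$;
\item $E_{1j},U_a,U_b$, provided $j\notin\{a,b\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Every divisor of degree zero supported on $S_0$ is the divisor of an element of $T_0$. Since $|S_0|=5$, for any four places in $S_0$ some element of $T_0$ has positive valuation at all of them.
The same holds for $T_1$ and $S_0\cup\{t\}$.
This proves (a), since the coordinates $\tau_i$ can be chosen independently.

For (b) and (c), let $u\in T_1$ have positive valuation at all the chosen places.
In (b), take $\tau_i=u^{1-i}$. In (c), take $\tau_i=u^{7-i}$ for $i\geq2$, and choose $\tau_1$ as in (a).
In (d), choose the coordinates other than $\tau_j$ as in (a). Then give $\tau_j$ sufficiently negative valuation at the place chosen for $E_{1j}$.
\end{proof}

For $a,b\in I$, put $W_{ab}=U_a\otimes U_b$. For $J\subset I$, put $W_J=\bigoplus_{a,b\in J}W_{ab}$, and write $W=W_I$.
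Let $\Lambda$ be the group generated by $T$, the groups $E_{ij}$ and the groups $W_{ab}$, subject to the following relations.
\begin{enumerate}[label=(R\arabic*)]
\item The relations of the semidirect products $E_{ij}\rtimes T$ and $W_{ab}\rtimes T$.
\item Any two of the groups $W_{ab}$ commute; $E_{ij}$ commutes with $E_{i'j'}$ if $j\neq i'$ and $j'\neq i$; and $E_{ij}$ commutes with $W_{ab}$ if $j\notin\{a,b\}$.
\item $[E_{ij}(r),E_{jl}(r')]=E_{il}(rr')$; and for $i\geq2$ and $j\in\{a,b\}$, conjugation by $E_{ij}$ acts on $W_{ab}$ as $E_{ij}$ does in $U\otimes U$.
\end{enumerate}
All of these hold in $(U\otimes U)\rtimes H$, so there is a natural homomorphism $\pi:\Lambda\to(U\otimes U)\rtimes H$.

\begin{lem}\label{lem:Lambda-fp}
The group $\Lambda$ is finitely presented.
\end{lem}
\begin{proof}
By Lemmas~\ref{lem:tame} and~\ref{lem:families}, each of the modules in (R1) is linked with itself, and each pair of modules in (R2) or (R3) is linked.
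By Theorem~\ref{thm:BS}, finitely many relations imply (R1).
Given (R1), each commutation relation in (R2) is $T$-invariant and preserved by addition in each variable. By Lemma~\ref{lem:propagate}, finitely many relations imply (R2).

A relation in (R3) has the form ${}^ey=y+y'$, with $e\in E_{ij}$ and $y$ in $E_{jl}$ or $W_{ab}$. Here $y'$ lies in
\[
E_{il},\qquad W_{ib},\qquad W_{ai},\qquad\text{or}\qquad W_{ij}+W_{ji}+W_{ii},
\]
and the last case occurs only when $a=b=j$.
By (R2), the relation is preserved by addition in $y$.
It is preserved by addition in $e$ as soon as conjugation by $E_{ij}$ is known to act correctly on $y'$.
This holds by (R2) in the first three cases, so Lemma~\ref{lem:propagate} applies to them. Once they are established, it also applies to the last case.
\end{proof}

The relations among $T$ and the $E_{ij}$ form the standard presentation of $H$.
So $\Lambda=\widetilde{W}\rtimes H$, where $\widetilde{W}$ is the normal closure of $W$. The map $\pi$ shows that $W$ embeds in $\widetilde{W}$.

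Let $E=E_{12}E_{13}\cdots E_{16}$, an abelian normal subgroup of $H$. Let $H'$ be generated by $T$ and the $E_{ij}$ with $i\geq2$.
Then $H=EH'$ and $H'$ normalizes $W$. Hence $\widetilde{W}$ is generated by the $E$-conjugates of $W$.
We write $\varepsilon=E_{12}(1)$. Note that, in the $H'$-module $W$,
\begin{equation}\label{eq:lower}
(E_{ij}(1)-1)W_{jb}=W_{ib},\qquad (E_{ij}(1)-1)W_{bj}=W_{bi}\qquad(2\leq i<j,\ b\neq j).
\end{equation}

\begin{lem}\label{lem:abelian}
The group $\widetilde{W}$ is abelian.
\end{lem}
\begin{proof}
Let $J=\{*,0,5,6\}$ and $L=E_{23}E_{24}$.
By \eqref{eq:lower}, $W$ is spanned by the $H'$-translates of $W_J$, and also by the $L$-translates of $W_{I\setminus\{2\}}$.
The center of $\widetilde{W}$ is $H$-invariant, so it suffices to show that it contains $W_J$.
Equivalently, we must show that ${}^ey$ centralizes $W$ for all $y\in W_J$ and $e\in E$.

Since $E_{12},E_{13},E_{14}$ centralize $y$, we may assume $e=E_{15}(r)E_{16}(r')$.
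Then $e=h^{-1}\varepsilon h\varepsilon^{-1}$ with $h=E_{25}(r)E_{26}(r')$. Hence
\[
{}^ey={}^{h^{-1}}z,\qquad\text{where}\quad z={}^{\varepsilon}y',\quad y'={}^hy\in W_{J\cup\{2\}} .
\]
Both $\varepsilon$ and $y'$ centralize $W_{I\setminus\{2\}}$, so $z$ does too.
Moreover, $\varepsilon^{-1}L\varepsilon\subset E_{13}E_{14}L$ centralizes $y'$, so $z$ centralizes $L$.
Therefore $z$ centralizes $W$. Since $h$ normalizes $W$, so does ${}^ey$.
\end{proof}

\begin{lem}\label{lem:iso}
The map $\pi$ is an isomorphism.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:abelian}, $\widetilde{W}$ is a $kH$-module, which we write additively.
Put $\partial_j(r)=E_{1j}(r)-1$. These operators commute with each other.

Let $2\leq i<j$ and $l\in I\setminus\{i,j\}$.
Apply the identity $E_{1i}(r)E_{ij}(r')=E_{1j}(rr')E_{ij}(r')E_{1i}(r)$ to $ae_j\otimes be_l\in W$.
Since $E_{1i}$ fixes $W_{jl}$ and $E_{1j}$ fixes $W_{il}$, we obtain
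\[
\partial_i(r)(r'ae_i\otimes be_l)=\partial_j(rr')(ae_j\otimes be_l).
\]
Take $r=1$, and then $r'=1$. It follows that, for fixed $l\in I$, the element $\partial_j(r)(ae_j\otimes be_l)$ depends only on $ra$ and $b$, and not on $j\in\{2,\dots,6\}\setminus\{l\}$.
The same holds with the tensor factors exchanged.
Changing one index at a time, we see that $\partial_j(r)\partial_l(r')(ae_j\otimes be_l)$ depends only on $ra$ and $r'b$, and not on the distinct indices $j,l\in\{2,\dots,6\}$.

We can therefore extend the inclusion of $W$ to a linear map $\sigma:U\otimes U\to\widetilde{W}$ by
\begin{gather*}
\sigma(ae_1\otimes be_l)=\partial_j(1)(ae_j\otimes be_l),\qquad \sigma(be_l\otimes ae_1)=\partial_j(1)(be_l\otimes ae_j),\\
\sigma(ae_1\otimes be_1)=\partial_j(1)\partial_l(1)(ae_j\otimes be_l),
\end{gather*}
with $j\neq l$ throughout.
Then $\pi\sigma$ is the identity. It remains to show that the image $\Sigma$ of $\sigma$ is all of $\widetilde{W}$, that is, $EW\subset\Sigma$.

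\begin{enumerate}[label=(\roman*)]
\item We have $EW_{ab}\subset\Sigma$, except possibly when $a=b\in\{2,\dots,6\}$. Indeed, only $E_{1a}$ and $E_{1b}$ can act nontrivially on $W_{ab}$, and we have just computed $\partial_a(r)$, $\partial_b(r')$ and their product on it.

\item The subspace $\Sigma$ is invariant under $E_{ij}$ for $2\leq i<j$. This is clear on $W$. In the formulas defining $\sigma$, choose the auxiliary indices outside $\{i,j\}$, which is possible because five indices are available. Then $E_{ij}$ commutes with the operators $\partial$ involved and fixes the corresponding basis vectors, and the claim follows.

\item Let $y\in W_{ii}$ with $2\leq i\leq5$. By \eqref{eq:lower}, $y=(g-1)y'$ with $g=E_{i6}(1)$ and $y'\in W_{i6}$. For $e\in E$, (i) and (ii) give
\[
ey=g(g^{-1}eg)y'-ey'\in\Sigma .
\]

\item Let $y\in W_{66}$, on which $E$ acts through $E_{16}$. With $g=E_{26}(r)$, we have $E_{16}(r)y=g^{-1}\varepsilon gy$. Now $gy\in W_{\{2,6\}}$ and $\varepsilon$ fixes $W_{66}$, so $\varepsilon gy\in\Sigma$ by (i) and (iii). By (ii), $E_{16}(r)y\in\Sigma$.
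\end{enumerate}
This covers all the summands of $W$.
\end{proof}

\begin{prop}\label{prop:Gamma-fp}
The groups $H$ and $\Gamma$ are finitely presented.
\end{prop}
\begin{proof}
The group $(U\otimes U)\rtimes H$ is finitely presented by Lemmas~\ref{lem:Lambda-fp} and~\ref{lem:iso}.
In characteristic $3$, the symmetric square $V$ is a direct summand of $U\otimes U$. So $V\rtimes H$ and $H$ are retracts of this group, and retracts of finitely presented groups are finitely presented.
\end{proof}

\subsection{Being finitely presented}\label{subsec:fp}

Let $D=\OO^2$. We first prove that $C(X,D)\rtimes\Gamma$ is finitely presented, and then realize each $G_m$ as a quotient of it.

The ring $\OO$ is a basic $\FF_7\Delta$-module with three places, and any two of them are zeros of some element of $\Delta$.
By Lemma~\ref{lem:tame}, $\OO$ is linked with itself. Hence $\OO^n\rtimes\Delta$ is finitely presented for every $n$, by Theorem~\ref{thm:BS}.
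It follows that the amalgam
\[
\mathcal{G}_0=\Gamma*_{H\times\Delta}\bigl(H\times(D\rtimes\Delta)\bigr)
\]
is finitely presented.
Sending $D$ to the constant functions defines an epimorphism $\rho:\mathcal{G}_0\to C(X,D)\rtimes\Gamma$.
Let $\mathcal{G}$ be any quotient of $\mathcal{G}_0$ through which $\rho$ factors. We keep the name $\rho$ for the induced map.

In what follows, $F$ denotes a finite subspace of $U$ containing $e_*$, and $\langle u,v\rangle$ denotes the span of $e_*,u,v$. We use $\langle u\rangle$ similarly.
Let $V_F\subset V$ be the span of the products of two elements of $F$, and let $K_F<\mathcal{G}$ be generated by the $V_F$-conjugates of $D$.
Then $\rho(K_F)$ is the group $C_F$ of those functions $X\to D$ whose value at $x$ depends only on $x|_F$.

\begin{defn}
We call $F$ \emph{faithful} if $\rho$ is injective on $K_F$.
\end{defn}

Faithfulness passes to subspaces, and it is $H$-invariant because $H$ centralizes $D$.

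Any given $F$ can be made faithful by imposing finitely many relations from $\ker\rho$.
Indeed, $K_F\rtimes\Delta$ is finitely generated and maps onto the finitely presented group $C_F\rtimes\Delta$. So the kernel of this map is finitely normally generated.

The next lemma is the heart of the proof.

\begin{lem}\label{lem:key}
Let $F$ and $\langle u\rangle$ be faithful. Suppose that $F$ is contained in the span of the elements $v\in U$ for which $\langle u,v\rangle$ is faithful. Then $F'=F+ku$ is faithful.
\end{lem}
\begin{proof}
We may assume $u\notin F$.
Since $\langle u\rangle$ is faithful, $K_{\langle u\rangle}=D_0\times D_1\times D_2$, where $D_i\cong D$ maps onto the functions in $C_{\langle u\rangle}$ supported on $\{u=i\}$.
We decompose each $d\in D$ accordingly as $d=d_0d_1d_2$.

If $\langle u,v\rangle$ is faithful, then the element $(u-i)v\in V$ centralizes $D_i$, because this function vanishes on $\{u=i\}$.
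The condition is additive in $v$. Therefore
\begin{equation}\label{eq:control}
(u-i)F\ \text{ centralizes }\ D_i\qquad(i\in k).
\end{equation}
Let $A_i$ be generated by the subgroups ${}^vD_i$ with $v\in F$, and let $A$ be generated by $A_0,A_1,A_2$.

\smallskip
\emph{Step 1: $A_i$ commutes with $A_j$ for $i\neq j$.}
Given $v,v'\in F$, put
\[
q=\frac{(u-j)v-(u-i)v'}{i-j}\in V .
\]
Then $q-v\in(u-i)F$ and $q-v'\in(u-j)F$.
By \eqref{eq:control}, ${}^vD_i={}^qD_i$ and ${}^{v'}D_j={}^qD_j$. These subgroups commute because $D_i$ and $D_j$ do.

\smallskip
\emph{Step 2: $A$ is abelian.}
For $v,v'\in F$ and $d,d'\in D$, put $z_i=[{}^vd_i,{}^{v'}d_i']\in A_i$.
The group $K_F$ is abelian, so Step 1 gives
\[
z_0z_1z_2=[{}^vd,{}^{v'}d']=1 .
\]
Each $z_i$ thus lies both in $A_i$ and in the product of the other two subgroups. By Step 1, it is central in $A$.
Since $d_i^7=1$, it follows that $z_i^7=1$.

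Conjugation by $u\in V$ raises both ${}^vd_i$ and ${}^{v'}d_i'$ to the power $\zeta^i$, so it raises $z_i$ to the power $\zeta^{2i}$.
The three eigenvalues $1,\zeta^2,\zeta^4$ are distinct in $\FF_7$. Hence $z_0z_1z_2=1$ forces $z_0=z_1=z_2=1$.

\smallskip
\emph{Step 3: $\rho$ is injective on $A$.}
Write $F=ke_*\oplus F_0$. Since $e_*$ normalizes each $D_i$, Step 2 shows that $A$ is a quotient of the direct sum of the groups ${}^vD_i$, over $i\in k$ and $v\in F_0$.
The image of ${}^vD_i$ under $\rho$ is $D\cdot\zeta^v1_{\{u=i\}}$.
The scalar functions $\zeta^v1_{\{u=i\}}$ are linearly independent because $u\notin F$. So the direct sum maps injectively to $C(X,D)$.

\smallskip
\emph{Step 4: $K_{F'}\subset A$.}
Since $D\subset A$, it suffices to show that $V_{F'}=V_F+uF+ku^2$ normalizes $A$.
By \eqref{eq:control}, an element $uv$ with $v\in F$ acts on $A_i$ as $iv$ does.
The element $u^2$ normalizes each $D_i$, and hence each $A_i$.

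Finally, since $F$ is faithful, $K_F$ is generated by the ${}^vD$ with $v\in F$. Likewise $D_0D_1D_2$ is generated by the ${}^{ju}D$ with $j\in k$.
So $A$ is generated by the three subgroups ${}^{ju}K_F$, each of which is normalized by $V_F$.
\end{proof}

\begin{prop}\label{prop:full}
The group $C(X,D)\rtimes\Gamma$ is finitely presented.
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:tame} and~\ref{lem:families}(a), the modules $U_a$ with $a\in I$ are finitely generated over $T$, and any two of them are linked.
Let $\mathcal{S}_a$ be the union of the $T$-orbits of a finite generating set of $U_a$, and put $\mathcal{S}=\bigcup_{a\in I}\mathcal{S}_a$.
Impose finitely many relations on $\mathcal{G}_0$ so that, in the resulting group $\mathcal{G}$:
\begin{itemize}
\item $\langle u\rangle$ is faithful for every $u\in\mathcal{S}$;
\item $\langle u,v\rangle$ is faithful for every pair $(u,v)$ in the finite sets $\Phi\subset\mathcal{S}_a\times\mathcal{S}_b$ given by Lemma~\ref{lem:propagate}.
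\end{itemize}
The relation ``$\langle u,v\rangle$ is faithful'' on $\mathcal{S}_a\times\mathcal{S}_b$ is $T$-invariant. It is closed by Lemma~\ref{lem:key}, applied with $F=\langle v\rangle$, and by symmetry.
Hence $\langle u,v\rangle$ is faithful for all $u,v\in\mathcal{S}$.

Let $u\in\mathcal{S}_a$, and choose $j\in\{2,3\}\setminus\{a\}$.
Then $g=E_{1j}(1)$ fixes $u$, so $\langle u,v\rangle$ is faithful for every $v\in\mathcal{S}\cup g\mathcal{S}$.
This set spans $U$, because $g(re_j)-re_j=re_1$.
By $H$-invariance, every $u\in H\mathcal{S}$ therefore satisfies the hypotheses of Lemma~\ref{lem:key} for every faithful $F$.
By induction, the span of $e_*$ and finitely many elements of $H\mathcal{S}$ is faithful. Since $H\mathcal{S}$ spans $U$, every $F$ is faithful.

The kernel of $\mathcal{G}\to\Gamma$ is generated by the $V$-conjugates of $D$, so it is the directed union of the groups $K_F$.
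Thus $\rho:\mathcal{G}\to C(X,D)\rtimes\Gamma$ is an isomorphism.
\end{proof}

For a closed invariant subset $Z\subset X$, let $\II(Z)\subset C(X,\OO)$ be the submodule of functions vanishing on $Z$.

\begin{lem}\label{lem:ideals}
The $\Gamma$-modules $\II(X_1)$, $\II(X_2)$ and $\II(X_1\cup X_2)$ are finitely generated.
\end{lem}
\begin{proof}
The three sets are the common zero sets of the images of the equivariant maps
\[
\alpha:U_0\to V,\qquad \beta:U_0\to V,\qquad U_0\otimes U_0\to V,\quad u\otimes u'\mapsto\alpha(u)\beta(u').
\]
The modules $U_0$ and $U_0\otimes U_0$ are finitely generated by Lemmas~\ref{lem:tame} and~\ref{lem:families}(a).
So each of the three sets $Z$ is the common zero set of the $H$-translates of finitely many $q_1,\dots,q_n\in V$.
The support of any $\phi\in\II(Z)$ is compact, so it is covered by finitely many translates of the clopen sets $\{q_i\neq0\}$.
Hence the indicator functions of these $n$ sets generate $\II(Z)$.
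\end{proof}

\begin{prop}\label{prop:fp}
Every $G_m$ is finitely presented.
\end{prop}
\begin{proof}
Put $c=(s-1)^m$, and define a $\Gamma$-module map
\[
\Theta:C(X,\OO^2)\to M_m,\qquad (\phi,\phi')\mapsto\bigl(\phi|_{X_1},\,(\phi+c\phi')|_{X_2}\bigr).
\]
Given $(\phi_1,\phi_2)\in M_m$, choose $\phi'\in C(X,\OO)$ with $c\phi'=\phi_2-\phi_1$ on $Y$.
Then $\phi_1$ and $\phi_2-c\phi'$ agree on $Y$, so they have a common extension $\phi$ to $X$. Thus $\Theta$ is surjective.

We claim that
\[
\ker\Theta=\II(X_1\cup X_2)\cdot(1,0)+\II(X_2)\cdot(0,1)+\II(X_1)\cdot(-c,1).
\]
The right side is clearly contained in the left.
An element $(\phi,\phi')$ of the kernel vanishes on $Y$, since $\OO$ is a domain.
After splitting its support into two clopen pieces, we may assume that the support misses $X_2$ or misses $X_1$.
In the first case, write the element as $\phi\cdot(1,0)+\phi'\cdot(0,1)$. In the second, write it as $(\phi+c\phi')\cdot(1,0)+\phi'\cdot(-c,1)$.
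This proves the claim.

By Lemma~\ref{lem:ideals}, $\ker\Theta$ is a finitely generated module. So $G_m$ is the quotient of the finitely presented group of Proposition~\ref{prop:full} by finitely many relations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
By Proposition~\ref{prop:noniso}, there are integers $0=m_0<m_1<m_2<\cdots$ for which the groups $P_j=G_{m_j}$ are pairwise non-isomorphic. Put $G=G_0$.
The statements about index and solvability were checked in Section~\ref{subsec:construction}.
The rest follows from Propositions~\ref{prop:profinite}, \ref{prop:rf} and~\ref{prop:fp}.
\end{proof}

\begin{rmk}
We have not tried to minimize the derived length. It is at least three in any example, and we do not know whether three can be attained.
\end{rmk}

\section{Maximal subgroups of infinite index}\label{sec:main2}

We keep the notation of Section~\ref{sec:main1} and show that $G_0$ also has the following properties.

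\begin{thm}\label{thm:main2}
There exists a finitely presented residually finite solvable group with:
\begin{enumerate}[label=(\arabic*)]
\item an infinite chief factor;
\item $2^{\aleph_0}$ conjugacy classes of maximal subgroups of infinite index.
\end{enumerate}
\end{thm}

The maximal subgroups will be indexed by the minimal nonempty closed $H$-invariant subsets of $Y$, which we call \emph{minimal sets}.

\begin{lem}\label{lem:minimal}
The space $Y$ contains $2^{\aleph_0}$ minimal sets, and all of them are infinite.
\end{lem}
\begin{proof}
They are infinite by Lemma~\ref{lem:orbits}. For $x\in Y$, put
\[
\theta(x)=\sum_{n\geq0}x(t^{-n}e_1)\,t^n\in 1+tk[[t]] .
\]
We have $R=tR_0\oplus\bigoplus_{n\geq0}kt^{-n}$. By \eqref{eq:Y}, the map $\theta$ is therefore a continuous surjection onto $1+tk[[t]]$, and $x(re_1)$ is the constant term of $r\theta(x)\in k((t))$ for every $r\in R$.
Consequently $\theta(hx)=\tau_1^{-1}\theta(x)$, where $\tau_1\in T_0$ is the first diagonal entry of $h\in H$.

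The profinite group $1+tk[[t]]$ is not topologically finitely generated.
So its quotient by the closure of $T_0$ is an infinite profinite group, and has $2^{\aleph_0}$ elements.
The preimages in $Y$ of these elements are pairwise disjoint, nonempty, closed and invariant. Each contains a minimal set, by compactness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
The group $G_0$ is finitely presented, residually finite and solvable.
Let $Y'\subset Y$ be a minimal set, and identify $\OO/(s-1)$ with $\FF_7$.
The $\Gamma$-submodules of $C(Y',\FF_7)$ are its $H$-invariant ideals, so this module is simple. It is infinite by Lemma~\ref{lem:minimal}.
Let $M(Y')$ be the kernel of the epimorphism
\[
M_0\to C(Y',\FF_7),\qquad(\phi_1,\phi_2)\mapsto(\phi_1-\phi_2)|_{Y'}\bmod(s-1).
\]
Then $M_0/M(Y')$ is an infinite chief factor of $G_0$, and $M(Y')\rtimes\Gamma$ is a maximal subgroup of infinite index.

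Every conjugate of this subgroup meets $M_0$ in the normal subgroup $M(Y')$, which determines $Y'$.
Distinct minimal sets therefore give non-conjugate maximal subgroups. A countable group has at most $2^{\aleph_0}$ subgroups, so Lemma~\ref{lem:minimal} finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abe}
H.~Abels.
An example of a finitely presented solvable group.
In \emph{Homological group theory (Durham, 1977)}, London Math. Soc. Lecture Note Ser. 36, pages 205--211. Cambridge Univ. Press, 1979.

\bibitem{ACR}
A.~Arikan, G.~Cutolo, and D.~J.~S. Robinson.
On groups with countably many maximal subgroups.
\emph{J. Group Theory}, 21:253--271, 2018.

\bibitem{BL}
H.~Bass and A.~Lubotzky.
Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture.
\emph{Ann. of Math. (2)}, 151:1151--1173, 2000.

\bibitem{Bau}
G.~Baumslag.
A finitely presented metabelian group with a free abelian derived group of infinite rank.
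\emph{Proc. Amer. Math. Soc.}, 35:61--62, 1972.

\bibitem{BS}
R.~Bieri and R.~Strebel.
Valuations and finitely presented metabelian groups.
\emph{Proc. London Math. Soc. (3)}, 41:439--464, 1980.

\bibitem{Bri}
M.~R. Bridson.
The strong profinite genus of a finitely presented group can be infinite.
\emph{J. Eur. Math. Soc.}, 18:1909--1918, 2016.

\bibitem{BG}
M.~R. Bridson and F.~J. Grunewald.
Grothendieck's problems concerning profinite completions and representations of groups.
\emph{Ann. of Math. (2)}, 160:359--373, 2004.

\bibitem{Gro}
A.~Grothendieck.
Repr\'esentations lin\'eaires et compactification profinie des groupes discrets.
\emph{Manuscripta Math.}, 2:375--396, 1970.

\bibitem{Hall}
P.~Hall.
On the finiteness of certain soluble groups.
\emph{Proc. London Math. Soc. (3)}, 9:595--622, 1959.

\bibitem{KS}
S.~Kionke and E.~Schesler.
Amenability and profinite completions of finitely generated groups.
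\emph{Groups Geom. Dyn.}, 17:1235--1258, 2023.

\bibitem{Pic}
P.~F. Pickel.
Metabelian groups with the same finite quotients.
\emph{Bull. Austral. Math. Soc.}, 11:115--120, 1974.

\bibitem{PT86}
V.~P. Platonov and O.~I. Tavgen'.
On the Grothendieck problem of profinite completions of groups.
\emph{Dokl. Akad. Nauk SSSR}, 288:1054--1058, 1986.

\bibitem{PT90}
V.~P. Platonov and O.~I. Tavgen'.
Grothendieck's problem on profinite completions and representations of groups.
\emph{$K$-Theory}, 4:89--101, 1990.

\bibitem{Pyb}
L.~Pyber.
Groups of intermediate subgroup growth and a problem of Grothendieck.
\emph{Duke Math. J.}, 121:169--188, 2004.

\bibitem{Ros}
J.~E. Roseblade.
Group rings of polycyclic groups.
\emph{J. Pure Appl. Algebra}, 3:307--328, 1973.

\bibitem{Tav}
O.~I. Tavgen'.
Grothendieck's problem in the class of solvable groups.
\emph{Dokl. Akad. Nauk BSSR}, 31:873--876, 1987.

\end{thebibliography}

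\end{document}
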